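\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[Thm]{Example}
\newtheorem{remark}[Thm]{Remark}

\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\mathcal{G}_K}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cb}{\overline{c}}
\newcommand{\lp}{{}^{\perp}}

\begin{document}

\title{\bf Frobenius bands and resolvent degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We apply the $(G,c)$-bands of Francone and Leclerc \cite{FL} to the algebraic form of
Hilbert's thirteenth problem over a field of characteristic $p>0$. Using bands on which
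the shift acts as a Frobenius map, we show that the general equation of degree $n\ge 3$
can be solved by algebraic functions of $\lfloor (n-1)/2\rfloor$ variables. In particular,
Hilbert's octic conjecture is false in every positive characteristic. We also show that his
conjectures on the sextic and the septic fail for sets of primes $p$ of positive density.
\end{abstract}

{\small \tableofcontents}

\section{Introduction}

In \cite{FL}, Francone and Leclerc consider difference equations $g(s)=a(s)g(s+1)$ on a
simple algebraic group $G$, whose coefficients $a(s)$ lie in the cross-section $A$ that
Steinberg \cite{St} attached to a Coxeter element $c$. They call the solutions
$(G,c)$-bands. The dimension of $A$ is only the rank of $G$. Nevertheless, they prove that
a discrete gauge transformation brings into this form every equation with coefficients in
the much larger double coset $U\cb U$, where $U$ is a maximal unipotent subgroup. They use
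this normal form to study representations of quantum affine algebras. We are going to use
it to remove parameters from algebraic equations.

The resolvent degree $\rd_k(n)$ is the least $d$ such that the roots of the general
polynomial of degree $n$ over a field $k$ are compositions of algebraic functions of $d$
variables. Hilbert \cite{Hi} conjectured that, over the complex numbers,
\[
 \rd(6)=2,\qquad \rd(7)=3,\qquad \rd(8)=4 .
\]
These statements are known as the sextic conjecture, the algebraic form of the thirteenth
problem, and the octic conjecture (see \cite{FW}). For large $n$, Brauer \cite{Br} showed
that $\rd(n)\le n-m$ when $n>(m-1)!$ and $m\ge 4$. This was improved by Wolfson \cite{Wo}
and Sutherland \cite{Su}. By a theorem of Reichstein \cite{Re}, such upper bounds carry
over to every field. All the general bounds known to us, in any characteristic, have the
form $n-o(n)$.

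Edens and Reichstein \cite{ER} asked Hilbert's three questions in characteristic $p>0$,
and answered them negatively for a few primes: the sextic for $p=3$, the septic for some
$p\le 7$, and the octic for $p=2$. Their arguments use small finite classical groups and
invariant hypersurfaces of low degree. The octic conjecture remained open for every odd $p$.

We prove that in every positive characteristic
\[
 \rd_k(n)\le \left\lfloor\frac{n-1}{2}\right\rfloor,\qquad (n\ge 3).
\]
This disproves the octic conjecture for all $p$, and shows that $\rd_k(n)/n$ does not tend
to $1$. The link with bands is the following. In characteristic $p$, a Galois extension
with group in a finite classical group is described by a difference equation whose shift is
the Frobenius map. If this equation can be gauged into $A$, then the number of its
parameters is at most the rank of $G$. The main difficulty is to reach the Bruhat cell of
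$c$, where the cross-section theorem applies. We show that this can be done after solving
one auxiliary equation, for a classical group of smaller dimension.

In \S\ref{sec-Hilbert}, we review resolvent degree and state the main results, for the
symmetric groups (Theorem~\ref{thm-main}) and for the finite classical groups
(Theorem~\ref{thm-classical}). In \S\ref{sec-bands}, we introduce Frobenius bands and prove
the version of the cross-section theorem that we need. In \S\ref{sec-classical}, we explain
how to reach the Coxeter cell, and we deduce Theorem~\ref{thm-classical}. Finally, in
\S\ref{sec-equations}, we prove Theorem~\ref{thm-main} and draw consequences for equations
of small degree. For instance, in characteristic $5$ the septic can be solved by algebraic
functions of one variable.

The material of \S\ref{sec-bands} is essentially known. Frobenius versions of Steinberg's
theorem are due to Lusztig \cite{Lu1} and He and Lusztig \cite{HL}, in the context of
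Deligne--Lusztig varieties, and Albert and Maier \cite{AM} used the cross-section to construct
polynomials with prescribed Galois group. The flags of \S\ref{sec-classical} are of the kind
used by Lusztig \cite{Lu2} to describe the Coxeter varieties of classical groups. Our
contribution is the construction of such flags over fields that are not algebraically closed
(Propositions~\ref{prop-isotropic}, \ref{prop-BCD} and \ref{prop-unitary}), and the resulting
bounds. We prove nothing in characteristic $0$, and we settle the sextic and the septic only
for the primes listed in Corollary~\ref{cor-Hilbert}.

%%%%%%%%%%%%%%%%%%%%%%%
\section{Hilbert's conjectures}\label{sec-Hilbert}

\subsection{Algebraic functions of $d$ variables}

Fix a field $k$, and let $K$ be a field containing $k$. We say that a monic polynomial over
$K$ \emph{has $d$ parameters} if its coefficients generate a field of transcendence degree at
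most $d$ over $k$. A \emph{$d$-tower} over $K$ is a chain of fields
$K=K_0\subset K_1\subset\cdots\subset K_l$, where $K_{i+1}$ is obtained by adjoining to $K_i$
a root of a polynomial over $K_i$ with $d$ parameters. The next definition goes back to Brauer
\cite{Br} and to Arnold and Shimura \cite{AS}; see also \cite{FW,Re}.

\begin{Def}
The resolvent degree $\rd_k(\Gamma)$ of a finite group $\Gamma$ is the least $d$ such that,
for every field $K\supset k$, every Galois extension of $K$ whose group embeds in $\Gamma$
is contained in a $d$-tower over $K$. We write $\rd_k(n):=\rd_k(S_n)$.
\end{Def}

\begin{example}\label{exa-Bring}
Let $k=\mathbb{C}$, let $f$ be the general polynomial of degree $n\ge5$, and put
$L=K[X]/(f)$. A Tschirnhaus transformation replaces $f$ by the characteristic polynomial of a
generator $y$ of $L$. After adjoining square and cube roots to $K$, one can choose $y$ such that
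\[
 \Tr(y)=\Tr(y^2)=\Tr(y^3)=0 .
\]
This removes three coefficients, and rescaling $y$ removes one more parameter. Hence
$\rd_{\mathbb C}(n)\le n-4$. Hilbert's conjectures assert that this bound of Bring and
Hamilton is sharp for $n=6,7,8$. \qed
\end{example}

\subsection{Relation with absolute Galois groups}

Following \cite{AS,Re}, we replace towers by their limits. A field $K\supset k$ is
\emph{$d$-closed} if every polynomial over $K$ with $d$ parameters splits in $K$.
Thus, for all $t_1,\ldots,t_d\in K$, a $d$-closed field contains an algebraic closure of
$k(t_1,\ldots,t_d)$. We denote by $\Kb$ an algebraic closure of $K$, and by $\Gal$ the absolute
Galois group of $K$. Homomorphisms from $\Gal$ are always assumed to be continuous.

\begin{Lem}\label{lem-closed}
Let $d\ge1$.
\begin{enumerate}
\item We have $\rd_k(\Gamma)\le d$ if and only if, for every $d$-closed field $K$, every
homomorphism $\Gal\to\Gamma$ is trivial.
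\item If $K$ is $d$-closed, then $K$ is perfect, $K^*$ is divisible, and every homomorphism from
$\Gal$ to a finite solvable group is trivial.
\item The class of finite groups with $\rd_k\le d$ contains the solvable groups, and is closed
under subgroups and extensions.
\end{enumerate}
\end{Lem}

\begin{proof}
A $d$-tower over a $d$-closed field is constant, which gives one implication in (1).
For the converse, let $E/K$ be a Galois extension whose group embeds in $\Gamma$. The compositum
of two $d$-towers is a $d$-tower, so the union $K'\subset\Kb$ of all $d$-towers over $K$ is a
$d$-closed field. The group of $EK'/K'$ embeds in $\Gamma$, hence is trivial by assumption.
So $E\subset K'$, and since $E/K$ is finite, $E$ lies in a single tower.

The polynomials $X^n-a$ and $X^n-X-a$ have one parameter. Hence (2) follows from Kummer theory
and Artin--Schreier theory. Finally, (3) follows from (1) and (2).
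\end{proof}

\subsection{Beyond characteristic zero}

From now on $k$ has characteristic $p>0$. Our main result is the following.

\begin{Thm}\label{thm-main}
\begin{enumerate}
\item For every $n\ge3$ we have $\rd_k(n)\le\lfloor (n-1)/2\rfloor$.
\item If $p$ and $n\ge5$ are odd, and the Jacobi symbol $\left(\frac pn\right)$ is
different from $1$, then $\rd_k(n)\le (n-3)/2$.
\end{enumerate}
\end{Thm}

We will deduce it from a bound for classical groups. By a \emph{finite classical space} we mean a
finite-dimensional vector space $V_0$ over a finite field of characteristic $p$, endowed with a
nondegenerate form of one of three \emph{kinds}: alternating, Hermitian, or (only if $p$ is odd)
symmetric. Its \emph{Witt index} is the largest dimension of a totally isotropic subspace.
Its group of isometries is denoted by $\Isom(V_0)$.

\begin{Thm}\label{thm-classical}
Let $d\ge1$. If $V_0$ is a finite classical space of Witt index at most $d$, then
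$\rd_k(\Isom(V_0))\le d$.
\end{Thm}

Thus the groups $Sp_{2d}(q)$ and $U_{2d+1}(q)$, and for odd $q$ the groups $O_{2d+1}(q)$ and
$O^-_{2d+2}(q)$, have resolvent degree at most $d$, for every power $q$ of $p$.
Theorem~\ref{thm-classical} will be proved in \S\ref{subsec-proof-classical}, and
Theorem~\ref{thm-main} in \S\ref{subsec-proof-main}.

%%%%%%%%%%%%%%%%%%%%%%%
\section{Frobenius bands}\label{sec-bands}

In this section and the next one, $K$ is a $1$-closed field. It is perfect, and it contains an
algebraic closure $\F$ of $\F_p$. We fix a power $q$ of $p$. We write $\sigma$ for the automorphism
$x\mapsto x^q$ of $\Kb$, and also for its entrywise action on vectors and matrices.

\subsection{Lang's equation}

Let $G$ be a connected linear algebraic group over $\F$, and let $F$ be the Frobenius endomorphism
of an $\F_q$-structure on $G$. Then $F$ acts bijectively on $G(K)$ and $G(\Kb)$, and commutes with
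$\Gal$. Its fixed points form a finite subgroup $G^F$ of $G(\F)$.
By Lang's theorem \cite{La}, the morphism $g\mapsto gF(g)^{-1}$ is surjective. So, for $m\in G(K)$,
the equation
\begin{equation}\label{eq-Lang}
 g=m\,F(g)
\end{equation}
has a solution in every algebraically closed field that contains $\F$ and the coordinates of $m$.
The solutions in $G(\Kb)$ form one coset $gG^F$. We say that $m$ is \emph{split} if one of them,
and hence all of them, belong to $G(K)$.

The group $G(K)$ acts on itself by \emph{Frobenius gauge transformation}:
\[
 h\cdot m:=h\,m\,F(h)^{-1},\qquad (h,m\in G(K)).
\]
If $g$ solves (\ref{eq-Lang}) for $m$, then $hg$ solves it for $h\cdot m$. Hence being split is a
gauge invariant property.

\begin{Lem}\label{lem-Lang}
If every homomorphism $\Gal\to G^F$ is trivial, then every $m\in G(K)$ is split. The converse holds
if $G$ is $GL_N$, $Sp_N$, or (for odd $p$) $SO_N$.
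\end{Lem}

\begin{proof}
If $g$ solves (\ref{eq-Lang}), then $\gamma\mapsto g^{-1}\gamma(g)$ is a homomorphism $\Gal\to G^F$,
and it is trivial if and only if $g\in G(K)$. This proves the first statement.

For the groups listed, the Galois cohomology set $H^1(K,G)$ is trivial. For $GL_N$ and $Sp_N$ this is
true over any field, and for $SO_N$ it holds because every element of $K$ is a square. So every
homomorphism $\rho:\Gal\to G^F$ can be written as $\rho(\gamma)=g^{-1}\gamma(g)$ with $g\in G(\Kb)$.
The element $m:=gF(g)^{-1}$ is fixed by $\Gal$. If it is split, then $g\in G(K)$ and $\rho$ is trivial.
\end{proof}

It will be useful to have a coordinate-free version for $GL_N$. A \emph{Frobenius module} is a
finite-dimensional $K$-vector space $V$ with a $\sigma$-semilinear bijection $\Phi:V\to V$.
We extend $\Phi$ semilinearly to $V\otimes\Kb$. By Lang's theorem, the \emph{solution space}
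\[
 V_0:=\{v\in V\otimes\Kb\mid \Phi v=v\}
\]
is an $\F_q$-form of $V\otimes \Kb$. The group $\Gal$ acts on $V_0$, and this action is trivial if and
only if $V_0\subset V$. For $V=K^N$ and $\Phi=m\sigma$, this says that $m$ is split.

\subsection{The cross-section $A$}

Assume now that $G$ is reductive. Let $T\subset B$ be an $F$-stable maximal torus and Borel subgroup.
Let $U$ and $U^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup, and let
$R=R^+\sqcup R^-$ be the root system. There is a diagram automorphism $\delta$ such that
$F(U_\alpha)=U_{\delta(\alpha)}$ for every root subgroup $U_\alpha$. Choose simple reflections
$s_1,\ldots,s_r$, one in each $\delta$-orbit. Put $c:=s_1\cdots s_r$, and let $\cb\in G(\F)$ be a
representative of $c$. Then
\[
 A:=(U\cap cU^-c^{-1})\,\cb
\]
is an affine space of dimension $r$ over $\F$. For $\delta=1$ it is Steinberg's cross-section.

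\begin{Def}
A Frobenius band is a sequence $g(s)=F^s(g)\ (s\in\Z)$, where $g\in G(\Kb)$ solves
{\rm(\ref{eq-Lang})} for some $m=a\in A(K)$.
\end{Def}

If $\delta=1$ and $\cb\in G^F$, then $g(s)g(s+1)^{-1}=F^s(a)\in A$ for every $s$. So a Frobenius band
satisfies the defining condition of a $(G,c)$-band \cite[\S4.2]{FL}, and the shift acts on it by $F$.
In the same way, the Frobenius gauge transformation is the discrete gauge transformation of
\cite[\S6.3]{FL}, restricted to sequences on which the shift acts by $F$.

\begin{example}\label{exa-companion}
Let $G=SL_N$ and $F=\sigma$. Then $A$ consists of the companion matrices, with first row
$(a_1,\ldots,a_N)$, where $a_N=(-1)^{N-1}$, and with $1$ on the subdiagonal. The columns of $g$ have the
form $(y,y^q,\ldots,y^{q^{N-1}})$, where
\[
 y=a_1y^q+a_2y^{q^2}+\cdots+a_Ny^{q^N}.
\]
So a Frobenius band is an $(\infty\times N)$-array $\bigl[y_j^{q^s}\bigr]$, built from a basis of the roots
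of an additive polynomial. For $G=Sp_4$, in the basis of \S\ref{subsec-four} below and for a suitable $\cb$,
the elements of $A$ are
\[
 a=\begin{pmatrix} t_1&-t_2&1&0\\ 1&0&0&0\\ 0&t_1&0&1\\ 0&-1&0&0\end{pmatrix},
\]
and the entries of the first row of $g$ satisfy
\[
 y^{q^4}-t_1^q\,y^{q^3}+t_2\,y^{q^2}-t_1\,y^q+y=0 .
\]
Symplectic polynomials of this shape are studied in \cite{El,AM}. For us, they play the role that Bring's
normal form plays for the quintic. \qed
\end{example}

For the general linear groups, companion matrices are easy to reach.

\begin{Lem}\label{lem-GL}
We have $\rd_k(GL_N(\F_q))\le N$.
\end{Lem}

\begin{proof}
Let $K$ be $N$-closed, let $(V,\Phi)$ be a Frobenius module of dimension $N$, and let $0\ne y\in V$.
The vectors $\Phi^iy\ (i\ge0)$ span a submodule, with a basis $y,\ldots,\Phi^{l-1}y$ for some $l\le N$.
In this basis $\Phi$ is given by a companion matrix, with at most $l$ entries different from $0$ and $1$.
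These entries lie in an algebraically closed subfield of $K$, so the submodule has a basis of $\Phi$-fixed
vectors. Hence $V$ is spanned by fixed vectors, and we conclude by Lemmas~\ref{lem-Lang} and~\ref{lem-closed}.
\end{proof}

\subsection{Gauge transformations into the cross-section}

Put $\tau:=c\delta$, acting on $R$. We will only need groups satisfying the following condition:
\begin{equation}\label{eq-star}
 \mbox{there exists $\kappa\ge1$ such that}\quad \tau^\kappa(R^-)=R^+\quad\mbox{and}\quad |R^+|=\kappa r .
\end{equation}
The next theorem is a form of the results of \cite{Lu1,HL}. We prove it by the method of
\cite[\S6.3]{FL}, which becomes very short under (\ref{eq-star}).

\begin{Thm}\label{thm-cross}
Assume {\rm(\ref{eq-star})}. Then every $m\in G(K)$ lying in $BcB$ is gauge equivalent to an element of $A(K)$.
\end{Thm}

\begin{proof}
Let $\phi(h):=\cb F(h)\cb^{-1}$. Since $K$ is perfect, we have $\phi(U_\alpha(K))=U_{\tau(\alpha)}(K)$. Moreover
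\[
 h\cdot(z\cb)=\bigl(hz\,\phi(h)^{-1}\bigr)\,\cb,\qquad (h,z\in G(K)).
\]
Write $m=b_1\cb\, b_2$ with $b_1,b_2\in B(K)$. Acting by $F^{-1}(b_2)$, we may assume that $m=ut\cb$ with
$u\in U(K)$ and $t\in T(K)$. On the cocharacter lattice of $T$, the map $\phi$ is $q$ times an automorphism
of finite order. So $h\mapsto h\phi(h)^{-1}$ is an isogeny of $T$. It is surjective on $T(K)$, because $K^*$
is divisible. Acting by $T(K)$, we may therefore assume that $m=u\cb$.

For $0\le j\le\kappa$, put $R_j:=R^+\cap\tau^j(R^-)$. Then $R_0=\emptyset$, $|R_1|=r$ and $R_\kappa=R^+$.
Sorting the roots $\alpha\in R_j$ by the sign of $\tau^{-1}(\alpha)$, we get
$R_j\subset R_1\cup\tau(R_{j-1})$, so $|R_j|\le r+|R_{j-1}|$. Since $|R_\kappa|=\kappa r$, all these inequalities
are equalities. Hence
\[
 R_j=R_1\sqcup\tau(R_{j-1}),\qquad (1\le j\le\kappa).
\]
Let $U_j$ be the group of $K$-points of $U\cap\phi^j(U^-)$. It is the product, in any order, of the groups
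$U_\alpha(K)$ with $\alpha\in R_j$ \cite[Proposition 28.1]{Hum}. It follows that
\[
 U_1\subset U_j=U_1\,\phi(U_{j-1}),\qquad (1\le j\le\kappa).
\]
Suppose that $u\in U_j$ with $j\ge2$, and write $u=b\,\phi(v)$ with $b\in U_1$ and $v\in U_{j-1}$. Then
\[
 v\cdot(u\cb)=vb\,\cb,\qquad vb\in U_{j-1}.
\]
Starting from $U_\kappa=U(K)$, after $\kappa-1$ such steps we arrive in $U_1\cb=A(K)$.
\end{proof}

Let $\overline{C}$ be the closure of the Coxeter cell $BcB$. It is the union of the cells $BwB$, where $w$
runs over the subwords of $s_1\cdots s_r$.

\begin{Cor}\label{cor-closure}
Assume {\rm(\ref{eq-star})}, and let $K$ be $d$-closed, with $d\ge r\ge1$. Suppose that $\rd_k(P^F)\le d$ for
every proper $F$-stable parabolic subgroup $P\supset B$. Then every $m\in G(K)$ lying in $\overline C$ is split.
\end{Cor}

\begin{proof}
Let $m\in BwB$. If $w=c$, then by Theorem~\ref{thm-cross} we may assume that $m\in A(K)$.
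Let $t_1,\ldots,t_r\in K$ be its coordinates in $A$. A Frobenius band for $m$ exists over an algebraic closure of
$\F(t_1,\ldots,t_r)$, and $K$ contains such a field because $r\le d$. So $m$ is split.

If $w\ne c$, then $w$ involves no reflection from the $\delta$-orbit of some $s_j$. So $m$ belongs to a proper
$F$-stable parabolic subgroup $P\supset B$, and we apply Lemma~\ref{lem-Lang} to $P$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Classical groups and the Coxeter cell}\label{sec-classical}

\subsection{Four families}\label{subsec-four}

Let $e_1,\ldots,e_N$ be the standard basis of $K^N$, and let $E_i$ be the span of $e_1,\ldots,e_i$.
Let $J$ be the $N\times N$ matrix with $1$ on the antidiagonal and $0$ elsewhere. We define $Sp_N$ and $SO_N$
by means of the alternating or symmetric form such that
\[
 \langle e_i,e_j\rangle=J_{ij},\qquad (i\le j).
\]
For $r\ge1$, we consider the following pairs $(G,F)$, where $p$ is odd in types $B$ and ${}^2D$:
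\[
\begin{array}{c|c|c|c|c}
 \mbox{type}&N&G&F(g)&G^F\\ \hline
 C&2r&Sp_N&\sigma(g)&Sp_{2r}(q)\\
 B&2r+1&SO_N&\sigma(g)&SO_{2r+1}(q)\\
 {}^2D&2r+2&SO_N&\iota\,\sigma(g)\,\iota&SO^-_{2r+2}(q)\\
 {}^2A&2r\mbox{ or }2r+1&GL_N&J\,{}^t\sigma(g)^{-1}J&U_N(q)
\end{array}
\]
Here $\iota$ is the reflection exchanging $e_{r+1}$ and $e_{r+2}$. In each case $G^F$ has index at most $2$ in the
isometry group of a finite classical space of dimension $N$ and Witt index $r$.

We take $T$ diagonal and $B$ upper triangular, and we denote by $\varepsilon_i$ the weight of $e_i$.
The reflection $s_i\ (1\le i\le r)$ exchanges $\varepsilon_i$ and $\varepsilon_{i+1}$, except that in types $B$
and $C$ the reflection $s_r$ changes the sign of $\varepsilon_r$.

\begin{Lem}\label{lem-star}
The four families satisfy {\rm(\ref{eq-star})}.
\end{Lem}

\begin{proof}
In types $C$, $B$, ${}^2D$, put $\nu:=\lfloor N/2\rfloor$. Then $|R^+|=\nu r$, and $\tau$ acts by
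$\varepsilon_1\mapsto\varepsilon_2\mapsto\cdots\mapsto\varepsilon_\nu\mapsto-\varepsilon_1$.
So $\tau^\nu=-1$ and we take $\kappa=\nu$.

In type ${}^2A$ we have $\delta(\varepsilon_i)=-\varepsilon_{N+1-i}$, so $-\tau$ permutes the $\varepsilon_i$'s.
This permutation is the cycle $(1,N,2,N-1,\ldots,r+1)$ of length $N$ if $N$ is odd, and the cycle
$(1,N,2,N-1,\ldots,r)$ of length $N-1$ if $N$ is even. Let $\kappa$ be this length. It is odd, so $\tau^\kappa=-1$,
and $\kappa r=N(N-1)/2=|R^+|$.
\end{proof}

\subsection{Flags}

In type ${}^2A$, a \emph{flag} is a complete flag of $K^N$. In the other types, it is a chain
$W_1\subset\cdots\subset W_\nu$ of totally isotropic subspaces with $\dim W_i=i$, where $\nu=\lfloor N/2\rfloor$.
In type ${}^2D$, the totally isotropic subspaces of dimension $\nu=r+1$ form two families, and we require $W_\nu$ to
be in the family of $E_\nu$. Then $W_\nu$ is determined by $W_r$.

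The group $G(K)$ acts transitively on flags, and $B(K)$ is the stabilizer of $E_\bullet$. If two distinct flags
$h_1E_\bullet$ and $h_2E_\bullet$ differ only in their $j$th member, where $j\le r$, then $h_1^{-1}h_2\in Bs_jB$.

\begin{Lem}\label{lem-flags}
Let $m,h\in G(K)$, and put $W_\bullet:=hE_\bullet$ and $W'_\bullet:=mF(h)E_\bullet$. Suppose that
$W'_i\subset W_{i+1}$ for every $i\le r$ such that $W_{i+1}$ is defined, and that $W'_i=W_i$ for every $i>r$.
Then $h^{-1}\cdot m\in\overline C$.
\end{Lem}

\begin{proof}
For $0\le j\le r$, the sequence $(W'_1,\ldots,W'_j,W_{j+1},\ldots)$ is a flag. For $j=0$ it is $W_\bullet$, and for
$j=r$ it is $W'_\bullet$. The flags with indices $j-1$ and $j$ differ at most in their $j$th member. Hence
\[
 h^{-1}mF(h)\in(B\cup Bs_1B)\cdots(B\cup Bs_rB)=\overline C .\qedhere
\]
\end{proof}

Such flags will be produced from a single subspace.

\begin{Lem}\label{lem-chain}
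Let $\Phi$ be an automorphism of the lattice of subspaces of a finite-dimensional vector space. Let $W$ be a subspace
of dimension $l$ such that $\dim(W+\Phi W)\le l+1$. Then there is a chain $W_1\subset\cdots\subset W_l=W$ with
$\dim W_i=i$, and with $\Phi W_i\subset W_{i+1}$ for $i<l$.
\end{Lem}

\begin{proof}
We may assume that $l\ge2$. The subspace $W\cap\Phi^{-1}W$ has dimension at least $l-1$. Choose in it a subspace
$W_{l-1}$ of dimension $l-1$. Then $W_{l-1}+\Phi W_{l-1}\subset W$, and we conclude by induction on $l$.
\end{proof}

\subsection{Symplectic and orthogonal groups}

A Frobenius module $(V,\Phi)$ is \emph{polarized} if it carries a nondegenerate form, alternating or (for odd $p$)
symmetric, such that $\langle\Phi u,\Phi v\rangle=\langle u,v\rangle^q$. Its solution space $V_0$ is then a finite
classical space over $\F_q$, on which $\Gal$ acts by isometries.

Recall that a symmetric space of dimension $2\nu$ and determinant $D$ over $\F_q$ has Witt index $\nu$ if
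$(-1)^\nu D$ is a square, and Witt index $\nu-1$ otherwise. In the second case we say that it is of \emph{minus type}.

The next proposition is the key step. We modify $\Phi$ by a reflection or a transvection so that it acquires a fixed
vector. The modified module is then controlled by a smaller group.

\begin{Prop}\label{prop-isotropic}
Let $K$ be $d$-closed, with $d\ge1$. Let $(V,\Phi)$ be a polarized Frobenius module of dimension $N\ge2$. If the form is
symmetric, assume that $N\ge3$, and that $V_0$ is of minus type when $N$ is even. Suppose that
$\rd_k(\Isom(V_1))\le d$ for every finite classical space $V_1$ of the same kind as $V_0$ and of dimension $N-2$.
Then $V$ has a totally isotropic subspace $W$ of dimension $\nu=\lfloor N/2\rfloor$ such that
\[
 \dim(W+\Phi W)\le\nu+1 .
\]
\end{Prop}

\begin{proof}
We first find an isotropic vector $x\in V$ with $\langle x,\Phi x\rangle\ne0$. In coordinates, $\langle x,\Phi x\rangle$
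is a nonzero polynomial $\sum b_{ij}x_ix_j^q$. Since $K$ is infinite, this settles the alternating case.
In the symmetric case, the isotropic vectors form the cone over a smooth quadric of positive dimension. This quadric has
a $K$-point, because every element of $K$ is a square, so its $K$-points are Zariski dense. It is therefore enough to find
$x$ in $V\otimes\Kb$. As $N\ge3$, the space $V_0$ contains isotropic vectors $e,f$ with $\langle e,f\rangle=1$, and a vector
$z$ orthogonal to both with $\langle z,z\rangle=2\lambda\ne0$. For $t\in\Kb\setminus\F_q$, the vector $x=e+tz-\lambda t^2f$
is isotropic, and
\[
 \langle x,\Phi x\rangle=-\lambda(t^q-t)^2\ne0 .
\]

Now fix such an $x\in V$, and put $v:=\Phi x-x$. Then $\langle\Phi x,v\rangle=-\langle\Phi x,x\rangle\ne0$, so we can define
\[
 S(u):=u-\frac{\langle u,v\rangle}{\langle\Phi x,v\rangle}\,v,\qquad (u\in V).
\]
In the alternating case $S$ is a symplectic transvection. In the symmetric case we have
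$\langle v,v\rangle=2\langle\Phi x,v\rangle$, so $S$ is an orthogonal reflection. Hence $\Phi':=S\Phi$ is a second
structure of polarized Frobenius module on $V$, and $\Phi'x=x$.

Let $V_0'$ be the solution space of $\Phi'$. It contains $x$, and $x$ is fixed by $\Gal$. So $\Gal$ preserves the filtration
\[
 0\subset\F_qx\subset x^\perp\subset V'_0 ,
\]
and acts trivially on its first and last quotients. The middle quotient is a finite classical space of dimension $N-2$,
so by assumption $\Gal$ acts trivially on it too. Therefore the image of $\Gal$ in $\Isom(V_0')$ is a $p$-group. By
Lemma~\ref{lem-closed} it is trivial, that is, $V'_0\subset V$.

We claim that $V_0'$ has Witt index $\nu$. This is automatic, unless the form is symmetric and $N$ is even. In that case,
choose an orthonormal basis of $V$ and write $\Phi=m\sigma$, where $m$ is an orthogonal matrix. Let $g$ be a matrix whose
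columns form a basis of $V_0$. Then $g=m\,\sigma(g)$, so $(\det g)^{q-1}=\det m=\pm1$. The determinant of the form on $V_0$
is $(\det g)^2$, so it is a square in $\F_q$ if and only if $\det m=1$. Passing from $\Phi$ to $\Phi'$ changes the sign of
$\det m$. As $V_0$ is of minus type, $V_0'$ is not, and the claim follows.

Let $W\subset V$ be the $K$-span of a totally isotropic subspace of $V'_0$ of dimension $\nu$. Then $\Phi'W=W$, hence
$\Phi W=S^{-1}W\subset W+Kv$.
\end{proof}

\begin{Prop}\label{prop-BCD}
Let $(G,F)$ be of type $C$, $B$ or ${}^2D$, and let $K$ be $d$-closed, with $d\ge1$. Suppose that $\rd_k(\Isom(V_1))\le d$
for every finite classical space $V_1$ of the corresponding kind and of dimension $N-2$. Then every $m\in G(K)$ is gauge
equivalent to an element of $\overline C$.
\end{Prop}

\begin{proof}
Put $\Phi_0:=\iota\sigma$ in type ${}^2D$, and $\Phi_0:=\sigma$ otherwise, so that $F(g)=\Phi_0g\Phi_0^{-1}$. Then
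$\Phi:=m\Phi_0$ makes $K^N$ into a polarized Frobenius module. If $g$ solves (\ref{eq-Lang}), then $\Phi g=g\Phi_0$. So the
solution spaces of $\Phi$ and $\Phi_0$ are isometric, and in type ${}^2D$ they are of minus type.

Let $W$ be given by Proposition~\ref{prop-isotropic}. In type ${}^2D$, the map $\Phi$ exchanges the two families of maximal
totally isotropic subspaces. Replacing $W$ by $\Phi W$ if necessary, we may assume that $W$ is in the family of $E_\nu$.
Lemma~\ref{lem-chain} now gives a flag $W_\bullet=hE_\bullet$, with $h\in G(K)$, such that $\Phi W_i\subset W_{i+1}$ for $i<\nu$.

For $i\le r$ we have $\Phi_0E_i=E_i$, hence $W_i':=mF(h)E_i=\Phi W_i$. In type ${}^2D$, the subspaces $W'_{r+1}$ and $W_{r+1}$
are in the same family and both contain $\Phi W_r$, so they are equal. Thus Lemma~\ref{lem-flags} applies.
\end{proof}

\subsection{Unitary groups}

In type ${}^2A$, the auxiliary equation is obtained by restricting a form to a hyperplane.

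\begin{Prop}\label{prop-unitary}
Let $(G,F)$ be of type ${}^2A$, and let $K$ be $d$-closed, with $d\ge1$. Suppose that $\rd_k(U_{N-1}(q))\le d$. Then every
$m\in G(K)$ is gauge equivalent to an element of $\overline C$.
\end{Prop}

\begin{proof}
The formula
\[
 \beta(u,v):={}^t\sigma(v)\,J\,m^{-1}u,\qquad (u,v\in K^N),
\]
sets up a bijection between the elements $m\in GL_N(K)$ and the nondegenerate forms $\beta$ that are linear in $u$ and
$\sigma$-semilinear in $v$. For $h\in GL_N(K)$ we have
\begin{equation}\label{eq-dual}
 \beta\bigl(mF(h)e_i,\;he_j\bigr)=J_{ij}.
\end{equation}
In particular, if $m$ is split, then $\beta$ has Gram matrix $J$ in some basis. For a subspace $W$, put
$\lp W:=\{u\mid\beta(u,W)=0\}$. As $K$ is perfect, $W\mapsto\lp W$ is an inclusion reversing bijection, and
$\dim\lp W=N-\dim W$. So $\Phi W:=\lp(\lp W)$ defines an automorphism of the lattice of subspaces.
By (\ref{eq-dual}), the two flags of Lemma~\ref{lem-flags} are related by $W'_i=\lp W_{N-i}$.

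Since $K$ is infinite, there exists $x$ with $\beta(x,x)\ne0$. Let $H:=\lp(Kx)$. The vectors $v$ with $\beta(H,v)=0$ form the
line $Kx$, which is not contained in $H$. So $\beta$ is nondegenerate on $H$. By Lemma~\ref{lem-Lang} and our assumption on
$U_{N-1}(q)$, the space $H$ has a basis $f_1,\ldots,f_{N-1}$ such that $\beta(f_i,f_j)=0$ unless $i+j=N$.

Put $\mu:=N-1-r$, so that $\mu=r$ if $N$ is odd and $\mu=r-1$ if $N$ is even. Let $W$ be the span of $f_1,\ldots,f_\mu$, and let
$Y$ be the span of $f_1,\ldots,f_r$. Then $W\subset Y$ and $\beta(W,Y)=\beta(Y,W)=0$. This implies that
\[
 W+\Phi W\subset\lp Y\subset\lp W,\qquad \dim\lp Y=\mu+1 .
\]
Let $0=W_0\subset\cdots\subset W_\mu=W$ be given by Lemma~\ref{lem-chain}. We extend this chain to a complete flag by
\[
 W_{\mu+1}:=\lp Y,\qquad W_{N-i}:=\lp W_i\quad (0\le i\le\mu).
\]
If $N$ is odd, then $W_{\mu+1}$ is defined twice, but the two definitions agree because $Y=W$.

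For $i>r$ we have $N-i\le\mu$, so $W'_i=\lp W_{N-i}=W_i$. In particular $W'_r\subset W'_{r+1}=W_{r+1}$. For $i\le\mu$ we have
$W'_i=\Phi W_i\subset W_{i+1}$. Thus Lemma~\ref{lem-flags} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-classical}}\label{subsec-proof-classical}

Fix $d\ge1$, and call a finite classical space \emph{good} if its isometry group has resolvent degree at most $d$.
Spaces of dimension at most $1$ are good, since their isometry groups are cyclic.

Let $(G,F)$ belong to one of the four families, with $r\le d$, and let $V_0$ be the corresponding space.
Assume that all spaces of the same kind and of dimension $N-2,N-4,\ldots$ are good. In type ${}^2A$, assume also that the
Hermitian spaces of dimension $N-1$ are good. We claim that $V_0$ is good.

A proper $F$-stable parabolic subgroup $P\supset B$ stabilizes $E_j$ for some $1\le j\le r$. So $P^F$ stabilizes a totally
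isotropic subspace $Z\subset V_0$ of dimension $j$, and the kernel of
\[
 P^F\to GL(Z)\times\Isom(Z^\perp/Z)
\]
is a $p$-group. By Lemmas~\ref{lem-GL} and~\ref{lem-closed}, we get $\rd_k(P^F)\le d$.
Now let $K$ be $d$-closed and let $m\in G(K)$. By Proposition~\ref{prop-BCD} or Proposition~\ref{prop-unitary}, $m$ is gauge
equivalent to an element of $\overline C$. By Lemma~\ref{lem-star} and Corollary~\ref{cor-closure}, $m$ is split.
Lemmas~\ref{lem-Lang} and~\ref{lem-closed} then give $\rd_k(G^F)\le d$. As $G^F$ has index at most $2$ in $\Isom(V_0)$, the claim follows.

By induction on $N$, the alternating spaces of dimension at most $2d$ and the Hermitian spaces of dimension at most $2d+1$ are
good. So are the symmetric spaces of odd dimension at most $2d+1$, since in odd dimension the form is unique up to isometry and
scaling. The isometry group of a symmetric space of even dimension $N\le2d$ embeds in that of a space of dimension $N+1$, so these
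spaces are good too. The only remaining spaces of Witt index at most $d$ are the symmetric spaces of dimension $2d+2$ and minus type.
They are good by the claim in type ${}^2D$. \qed

%%%%%%%%%%%%%%%%%%%%%%%
\section{Bands and the general equation of degree $n$}\label{sec-equations}

\subsection{Proof of Theorem~\ref{thm-main}}\label{subsec-proof-main}

The groups $S_3$ and $S_4$ are solvable, so we may assume that $n\ge5$. Consider
\[
 M:=\Bigl\{x\in\F_p^n\ \Big|\ \sum_i x_i=0\Bigr\},\qquad \langle x,y\rangle:=\sum_i x_iy_i .
\]
The radical of this form on $M$ is the line of constant vectors if $p$ divides $n$, and is zero otherwise. If $p=2$, the form is
alternating on $M$. So in all cases the quotient $V_0$ of $M$ by its radical is a finite classical space, of dimension $n-2$ if $p$
divides $n$ and $n-1$ otherwise. The group $S_n$ acts on $V_0$ by isometries. A $3$-cycle acts nontrivially, so the action is
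faithful. The Witt index of $V_0$ is at most $\lfloor(n-1)/2\rfloor$, and (1) follows from Theorem~\ref{thm-classical}.

Let $p$ and $n=2\nu+1$ be odd. If $p$ divides $n$, then $V_0$ has dimension $2\nu-1$ and Witt index $\nu-1$. Otherwise $V_0$ has
dimension $2\nu$ and determinant $n$, being the reduction of the root lattice of type $A_{n-1}$. By quadratic reciprocity,
\[
 \left(\frac{(-1)^\nu n}{p}\right)=\left(\frac pn\right).
\]
If this symbol equals $-1$, then $V_0$ is of minus type, and its Witt index is again $\nu-1$. This proves (2). \qed

\begin{example}
Let us compare with Example~\ref{exa-Bring} for $n=8$ and odd $p$. Let $K$ be $2$-closed, let $f\in K[X]$ be a separable octic,
and put $L=K[X]/(f)$. The elements of trace zero of $L$ form a polarized Frobenius module of dimension $7$, with $\Phi(y)=y^p$ and
$\langle y,z\rangle=\Tr(yz)$. Since $\rd_k(O_5(p))\le2$, Proposition~\ref{prop-isotropic} and Lemma~\ref{lem-chain} give a nonzero
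$y$ such that $y$, $y^p$, $y^{p^2}$ lie in a totally isotropic subspace. Hence
\[
 \Tr(y)=\Tr(y^2)=\Tr(y^{1+p})=\Tr(y^{1+p^2})=0 .
\]
So there are four vanishing traces instead of three. The B\'ezout number $2(p+1)(p^2+1)$ of this system grows with $p$, and yet it
can be solved by algebraic functions of two variables. \qed
\end{example}

\subsection{The sextic, the septic and the octic}

We can now return to Hilbert's questions.

\begin{Cor}\label{cor-Hilbert}
Let $k$ be a field of characteristic $p>0$.
\begin{enumerate}
\item For every $p$, we have $\rd_k(8)\le3$.
\item If $p=7$ or $p\equiv3,5,6 \pmod 7$, then $\rd_k(7)\le2$.
\item If $p\equiv11,14\pmod{15}$, then $\rd_k(6)=1$.
\item If $p=5$, then $\rd_k(6)=\rd_k(7)=1$.
\end{enumerate}
\end{Cor}

\begin{proof}
Statements (1) and (2) are special cases of Theorem~\ref{thm-main}. For (3) and (4), we use the following facts
\cite[Table 8.6]{BHR}: the group $SU_3(p)$ contains the central extension $3.A_6$ if $p\equiv11,14\pmod{15}$, and $SU_3(5)$ contains
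the central extension $3.A_7$. Put $n=6$ or $n=7$ accordingly. By Theorem~\ref{thm-classical}, we have $\rd_k(3.A_n)\le1$.

Let $K$ be $1$-closed. By Lemma~\ref{lem-closed}, a homomorphism $\rho:\Gal\to S_n$ takes values in $A_n$. The obstruction to lifting
$\rho$ to $3.A_n$ lies in $H^2(K,\Z/3)$. Since $p\ne3$ and $K$ contains the cube roots of unity, this group is isomorphic to $K_2(K)/3$
by the Merkurjev--Suslin theorem \cite{MS}. It vanishes because $K^*$ is divisible. So $\rho$ lifts, the lift is trivial, and
$\rd_k(n)\le1$. Finally $1\le\rd_k(6)\le\rd_k(7)$, because $S_6\subset S_7$ and a $0$-tower only adjoins elements algebraic over $k$.
\end{proof}

The same method applies to the Weyl groups of type $E$. The first two govern the $27$ lines of a cubic surface and the $28$ bitangents of
a plane quartic. The bounds valid in every characteristic are $3$, $4$ and $5$ for $E_6$, $E_7$ and $E_8$ \cite{Re}, and the bound $2$ for
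$E_6$ was obtained in \cite{ER} for $p\le5$.

\begin{Cor}
For every $p$ we have $\rd_k(W(E_7))\le3$ and $\rd_k(W(E_8))\le4$. If $p\equiv5\pmod6$, then $\rd_k(W(E_6))\le2$.
\end{Cor}

\begin{proof}
The root lattices of types $E_6$, $E_7$, $E_8$ have determinants $3$, $2$, $1$. Modulo an odd prime not dividing the determinant, they give
symmetric spaces of dimensions $6$, $7$, $8$, on which the Weyl group acts faithfully by Minkowski's lemma. If $p\equiv5\pmod6$, then $-3$ is
not a square modulo $p$, so the first space is of minus type. For $p=2$, we use $W(E_7)\simeq\{\pm1\}\times Sp_6(2)$ and
$W(E_8)/\{\pm1\}\simeq O_8^+(2)\subset Sp_8(2)$. In all cases we conclude by Theorem~\ref{thm-classical} and Lemma~\ref{lem-closed}.
\end{proof}

\begin{remark}
Reichstein's inequality $\rd_k(n)\le\rd_{\mathbb C}(n)$ \cite{Re} would turn a lower bound in a single positive characteristic into a lower
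bound over $\mathbb{C}$. Corollary~\ref{cor-Hilbert} shows that the complex octic conjecture cannot be proved in this way, whichever prime is
chosen. In the other direction, the degrees of our auxiliary equations grow with $p$, and our argument gives no bound in characteristic $0$.
\end{remark}

\end{document}
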